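\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\newtheorem*{mainC}{Theorem C}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\A{{\mathcal A}}
\def\F{{\mathcal F}}
\def\HH{{\mathcal H}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\P{{\mathcal P}}
\def\eps{\varepsilon}

\begin{document}

\title[Stationary measures for Toeplitz and minimal subshifts]{Stationary measures for Toeplitz subshifts and for minimal subshifts on countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a generating probability measure on an infinite countable group $G$. We prove that every metrizable Choquet simplex is affinely homeomorphic to the set of $\mu$-stationary measures of a free minimal $G$-subshift. If $G$ is residually finite, the subshift can be taken Toeplitz over any prescribed odometer. This extends the realization theorem of Cortez and Petite to all such groups, including those with property (T). For amenable groups we also determine which faces of the simplex can be the set of invariant measures.
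\end{abstract}

\maketitle

\section{Introduction}

The {\it Toeplitz subshifts} of Jacobs and Keane \cite{JK} are topologically very close to odometers, but they can carry many more measures. Downarowicz \cite{Do} proved that their sets of invariant measures run over all metrizable Choquet simplices. Cortez and Petite \cite[Theorem A]{CP2} proved the same for every infinite, countable, amenable and residually finite group, and over every odometer of that group. Cecchi and Cortez \cite{CC} later realized every simplex by a minimal subshift on any congruent monotileable amenable group. Without amenability, Cecchi-Bernales, Cortez and G\'omez \cite{CCG} constructed, over every odometer, a uniquely ergodic Toeplitz subshift and, for every $r$, one with at least $r$ ergodic measures.

Amenability cannot simply be erased from the theorem of Cortez and Petite. Indeed, Glasner and Weiss \cite{GW} showed that the ergodic invariant measures of an action of a group with property (T) form a closed set. In this paper we show that the obstruction disappears for stationary measures, which exist for every action on a compact space.

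A probability measure $\mu$ on a countable group $G$ is {\it generating} if its support generates $G$ as a semigroup. A probability measure $\rho$ on a compact $G$-space $X$ is {\it $\mu$-stationary} if $\sum_g\mu(g)\,g\rho=\rho$. These measures form a Choquet simplex $\M_\mu(X)$, which contains the set $\M(X)$ of invariant probability measures as a closed face. Our main theorem reads as follows.

\begin{mainA}
Let $\mu$ be a generating probability measure on an infinite, countable, residually finite group $G$. Given a metrizable Choquet simplex $K$ and a $G$-odometer $O$, there is a Toeplitz $G$-subshift $X$ which is an almost 1-1 extension of $O$ and for which $\M_\mu(X)$ is affinely homeomorphic to $K$.
\end{mainA}

No symmetry, moment or entropy condition is imposed on $\mu$. The theorem applies to all infinite finitely generated linear groups, for instance to free groups and to $SL(3,\ZZ)$. Every countable amenable group carries a generating measure with trivial Poisson boundary \cite{KV,Ro}, and then $\M_\mu(X)=\M(X)$ for every $X$. So the theorem of Cortez and Petite is a special case of Theorem A.

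Residual finiteness is only needed for odometers to exist.

\begin{mainB}
Let $\mu$ be a generating probability measure on an infinite countable group $G$. For every metrizable Choquet simplex $K$ there is a free minimal $G$-subshift $X$ such that $\M_\mu(X)$ is affinely homeomorphic to $K$.
\end{mainB}

We can also prescribe which of the stationary measures are invariant.

\begin{mainC}
Suppose that the Poisson boundary of $(G,\mu)$ is not trivial, and let $F$ be a nonempty closed face of $K$. If $G$ is amenable, or if $F$ is a single point, then in Theorems A and B the subshift and the affine homeomorphism can be chosen so that $\M(X)$ corresponds to $F$.
\end{mainC}

Thus, whenever the boundary is not trivial, every simplex is realized by a subshift with exactly one invariant measure. For amenable groups $\M(X)$ is always a nonempty closed face, so the three theorems determine all the possible pairs $(\M_\mu(X),\M(X))$. For non-amenable groups we do not determine all the possible faces.

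The closest earlier result on stationary measures is due to Bowen, Hartman and Tamuz \cite{BHT}: if $\mu$ has finite entropy, then $\M_\mu(\{0,1\}^G)$ is the Poulsen simplex, whether or not $G$ has property (T). Hartman and Zimhoni \cite{HZ} recently constructed a minimal system which carries all the essentially free $\mu$-stationary actions.

As in \cite{GJ,CP2}, we write $K$ as an inverse limit of finite dimensional simplices and use the transition matrices to label nested towers. The towers in \cite{CP2} come from F\o lner sets. Ours live in the product of the odometer with the Poisson boundary, where the action is amenable; the idea of using this amenability comes from \cite{BHT}. A compact model of the boundary may carry unwanted stationary measures, and we eliminate them by giving a trivial label to the towers in which the ergodic averages are wrong. We then copy the labelled towers on very small pieces of the odometer, in the spirit of \cite{FW}. For Theorem B we need a substitute for the odometer. It is obtained by iterating the resampling algorithm of Moser and Tardos \cite{MT} for the Local Lemma. The Local Lemma was used in \cite{ABT,Be1} to construct free subshifts, and by Bernshteyn \cite{Be2} to control ergodic averages at every point.

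The background is collected in Section 2, and the towers are constructed in Section 3. In Section 4 we construct almost 1-1 extensions from a sequence of matrices and compute their stationary measures. Section 5 provides the substitute for the odometer, and Section 6 provides the matrices. The three theorems are deduced in Section 7.

\section{Basic definitions and background}

Throughout, $G$ is an infinite countable group with unit $e$, and $\mu$ is a generating probability measure on $G$. A {\it system} is a compact metric space with a continuous action of $G$. It is {\it free} if every point has trivial stabilizer, and {\it minimal} if every orbit is dense. A factor map between minimal systems is {\it almost 1-1} if some fiber is a single point. In that case the points which are alone in their fiber form a residual set.

Measures are Borel probability measures, and simplices are nonempty. For a finite set $I$ we write $\triangle(I)$ for the set of probability vectors on $I$. The norm $\|\cdot\|$ of a vector is its $\ell^1$-norm.

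\subsection{Subshifts and odometers}
For a compact metric space $\Sigma$, we let $G$ act on $\Sigma^G$ by $(gx)(h)=x(hg)$. A {\it subshift} is a closed invariant subset of $\Sigma^G$ with $\Sigma$ finite. It is {\it Toeplitz} if it is the orbit closure of a point $x$ such that, for every $h\in G$, the function $x$ is constant on $h\Gamma$ for some finite index subgroup $\Gamma$.

A {\it $G$-odometer} is a system $\varprojlim_n G/\Gamma_n$, where $(\Gamma_n)_n$ is a decreasing sequence of finite index normal subgroups with trivial intersection. It is free and minimal. A minimal subshift which is an almost 1-1 extension of an odometer is Toeplitz \cite{CP1}.

\subsection{Stationary measures}
See \cite{BS,Fu} for the facts in this subsection. The set $\M_\mu(X)$ is a metrizable Choquet simplex whose extreme points are the ergodic stationary measures. Since $\mu$ is generating, there are constants $c_g$, depending only on $\mu$ and $g$, such that
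\begin{equation}\label{harnack}
g\rho\leq c_g\,\rho\quad\text{for every stationary measure }\rho.
\end{equation}
Every nonempty compact convex set of measures which is stable under $\rho\mapsto\mu*\rho$ contains a stationary measure. In particular, stationary measures lift through factor maps.

We put $\mu_N=\frac1N\sum_{l=0}^{N-1}\mu^{*l}$. By the random ergodic theorem, if $\rho$ is stationary and ergodic, then $\mu_N*\delta_x\to\rho$ for $\rho$-almost every $x$. Also $\max_g\mu_N(g)\to0$. This follows from the mean ergodic theorem in $\ell^2(G)$, since a vector fixed by $\mu$ is $G$-invariant by strict convexity, and hence is zero.

We denote by $(B,\beta)$ the {\it Poisson boundary} of $(G,\mu)$, realized as a zero-dimensional system. The measure $\beta$ is stationary and ergodic. For every system $X$, the formula $\rho=\int\rho_b\,d\beta(b)$ gives a bijection between $\M_\mu(X)$ and the measurable equivariant maps $b\mapsto\rho_b$ from $B$ to the measures on $X$, taken modulo null sets. Three consequences of the uniqueness will be used: $\beta_b=\delta_b$; $\rho_b=\rho$ if $\rho$ is invariant; and $(f_*\rho)_b=f_*\rho_b$ for every equivariant Borel map $f$.

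\subsection{Amenable actions}
Zimmer \cite{Zi} proved that the action on $(B,\beta)$ is amenable, as are its ergodic extensions and all the ergodic nonsingular actions of amenable groups. By the theorem of Connes, Feldman and Weiss \cite{CFW}, the orbit relation of an amenable action is, outside a null set, an increasing union of Borel equivalence relations with finite classes.

\section{Suitable sequences of Kakutani-Rokhlin relations}

\begin{definition}
A {\em base} is a free minimal Cantor system $Z$ which has exactly one stationary measure $m$, this measure being invariant.
\end{definition}

The measure $m$ has full support and no atoms. In this section and the next one we fix a base and put
$$\Omega=B\times Z,\qquad \nu=\beta\times m.$$
The system $\Omega$ is free, and $\nu$ is stationary. We call $\pi:\Omega\to Z$ the projection.

\begin{lemma}\label{disint}
The measure $\nu$ is ergodic. If $T$ is a system and $\rho=\int\delta_\omega\times\rho^\omega\,d\nu(\omega)$ is a stationary measure on $\Omega\times T$, then $\rho^{g\omega}=g\rho^\omega$ for every $g$ and almost every $\omega$.
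\end{lemma}

\begin{proof}
Let $\nu'$ be a stationary measure bounded by a multiple of $\nu$. Its marginals are $\beta$ and $m$. So the marginals of $\nu'_b$ are $\delta_b$ and $m$, which gives $\nu'_b=\delta_b\times m$ and $\nu'=\nu$. Thus $\nu$ is extreme.

The measure $\rho_b$ projects to $\nu_b=\delta_b\times m$. Hence $\rho_b=\int\delta_{(b,z)}\times\rho^{(b,z)}\,dm(z)$ for almost every $b$. The second claim follows from $g\rho_b=\rho_{gb}$, the invariance of $m$ and the uniqueness of disintegrations.
\end{proof}

An equivalence relation $R$ on a free Cantor system is a {\it Kakutani-Rokhlin relation} (K-R relation) if its classes are $[\omega]_R=S(\omega)\omega$, where $S$ is a locally constant map into the finite subsets of $G$. The saturation $[A]_R$ of a clopen set $A$ is clopen. By (\ref{harnack}), for fixed $R$ the measure of $[A]_R$ is at most a constant times that of $A$. A K-R relation on $Z$ {\it lifts} to $\Omega$ by $S(b,z)=S(z)$. We write $\EE(\,\cdot\,|R)$ for the conditional expectation with respect to the saturated Borel sets.

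\begin{lemma}\label{towers}
There is an increasing sequence $(E_l)_{l\geq1}$ of K-R relations on $\Omega$ with the following properties.
\begin{enumerate}
\item The invariant set $\Omega_0=\{\omega:\bigcup_l[\omega]_{E_l}=G\omega\}$ has measure one.
\item For every Borel set $A$, $\EE(1_A|E_l)\to\nu(A)$ in $L^1(\nu)$.
\item Given $l$, $p\in\triangle(I)$ and $\eps>0$, there is a locally constant $E_l$-invariant map $\xi$ from $\Omega$ to the support of $p$ such that $\|\xi_*\nu-p\|\leq\eps$.
\end{enumerate}
If $G$ is amenable, the relations $E_l$ and the maps $\xi$ can be lifted from $Z$.
\end{lemma}

\begin{proof}
For (1) and (3) we work in $(Z,m)$ if $G$ is amenable, and in $(\Omega,\nu)$ otherwise. In both cases the action is amenable.

Let $E$ be a K-R relation, $D\subseteq G$ a finite set containing $e$, and $\eps>0$. To get (1) it suffices to find a K-R relation $E'\supseteq E$ such that $D\omega\subseteq[\omega]_{E'}$ outside a set of measure less than $\eps$. Take a finite set $D'$ with $[D\omega]_E\subseteq D'\omega$ for all $\omega$. There is a Borel equivalence relation with finite classes $S(\omega)\omega$ such that $D'\subseteq S(\omega)$ outside a set of measure less than $\eps/2$. Choose locally constant maps $S_k$ such that, for almost every $\omega$, $S_k(\omega)=S(\omega)$ for all large $k$.

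Call $\omega$ {\it $k$-good} if $e\in S_k(\omega)$ and $S_k(g\omega)=S_k(\omega)g^{-1}$ for all $g\in S_k(\omega)$. This is a clopen condition. If it holds at $\omega$, then it holds on $S_k(\omega)\omega$. So the sets $S_k(\omega)\omega$ with $\omega$ $k$-good, together with the remaining singletons, are the classes of a K-R relation $T_k$. Almost every $\omega$ is $k$-good for all large $k$. We can therefore fix $k$ such that $D'\omega\subseteq[\omega]_{T_k}$ outside a set of measure less than $\eps$. We obtain $E'$ by merging the $E$-classes which are contained in the same $T_k$-class.

For (3), observe that every $E_l$-class is a null set, so it has saturated clopen neighborhoods of arbitrarily small measure. By compactness there is a finite partition into saturated clopen sets of arbitrarily small measure, and we group its atoms according to $p$.

Finally, (2) follows from (1), the ergodicity of $\nu$ and the reverse martingale theorem.
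\end{proof}

\section{Almost 1-1 extensions with prescribed transition matrices}

A {\it marked sequence} consists of finite sets $I_n\supseteq J_n\ni0$ and nonnegative $I_n\times I_{n+1}$ matrices $M_n$, for $n\geq1$, such that
\begin{enumerate}
\item every column of $M_n$ is a probability vector, and $M_n(0,0)=1$;
\item if $j\in J_{n+1}$, then the column $M_n(\cdot,j)$ is supported on $J_n$.
\end{enumerate}
Its {\it associated pair} is
$$K=\varprojlim_n(\triangle(I_n),M_n),\qquad F=\{(k_n)_n\in K: k_n\text{ is supported on }J_n\text{ for every }n\}.$$
This section is devoted to the following result.

\begin{proposition}\label{construction}
Let $Z$ be a base and let $(K,F)$ be the pair associated to a marked sequence. Suppose that $G$ is amenable, or that $J_n=\{0\}$ for every $n$. Then there are a minimal system $X\subseteq Z\times\{0,1\}^G$, which is an almost 1-1 extension of $Z$, and an affine homeomorphism from $K$ onto $\M_\mu(X)$. If the Poisson boundary is not trivial, the image of $F$ is $\M(X)$.
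\end{proposition}

\subsection{Construction of the extension}
Fix finite sets $e\in G_1\subseteq G_2\subseteq\cdots$ with union $G$. If the boundary is not trivial, fix a clopen set $B_*\subseteq B$ with $0<\beta(B_*)<1$. Otherwise put $B_*=B$. If $G$ is amenable, everything provided by Lemma \ref{towers} is taken to be lifted from $Z$.

At step $n\geq1$ we define a K-R relation $R_n$ and a locally constant map
$$\lambda_n:\Omega\times I_{n+1}\to I_n$$
which is $R_n$-invariant in the first variable and satisfies $\lambda_n(\omega,0)=0$. It tells which label an $R_n$-class receives when the $R_{n+1}$-class containing it has a given label. For $l\leq n$ we write
$$\lambda_{l,n}(\omega,\cdot)=\lambda_l(\omega,\cdot)\circ\cdots\circ\lambda_{n-1}(\omega,\cdot):I_n\to I_l,$$
which is the identity if $l=n$. We also define a clopen set $U_n\subseteq Z$ such that $\lambda_n(\omega,\cdot)=0$ whenever $\pi\omega\in U_n$, and we extend a locally constant function $\varphi$, with values in $\{0,1\}$, to $W_n=U_1\cup\cdots\cup U_n$. Lastly, we keep in reserve a nonempty clopen set $O_n$ disjoint from $W_n$. We start from $W_0=\emptyset$ and $O_0=Z$. Step $n$ has five parts.

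\medskip
{\it (a) Places where the labels are recorded.} Choose pairwise disjoint nonempty clopen subsets $O'_n$ and $V_{n,i}$, $i\in I_n\setminus\{0\}$, of $O_{n-1}$, with $m(O'_n)<1/n$. For $i\neq0$ put
$$C_{n,i}=B\times V_{n,i}\ \text{ if }i\in J_n,\qquad C_{n,i}=B_*\times V_{n,i}\ \text{ if }i\notin J_n.$$
Choose $0<\eps_n\leq2^{-n}$ such that $\eps_n\leq2^{-n}\nu(C_{n,i})$ for every $i\neq0$. For $j\in I_n$ let
$$Q_{n,j}=\{\omega:\ \omega\in C_{l,i}\text{ and }\lambda_{l,n}(\omega,j)=i\text{ for some }l\leq n,\ i\in I_l\setminus\{0\}\}.$$
For $\omega$, $l$ and $i$ as in this formula, $\pi\omega\in O_{l-1}$, so $\pi\omega\notin W_{l-1}$. Moreover $\pi\omega\notin U_r$ for $l\leq r<n$, because $i\neq0$. Hence
\begin{equation}\label{avoid}
\pi(Q_{n,j})\cap W_{n-1}=\emptyset.
\end{equation}

\medskip
{\it (b) The towers.} Choose a clopen partition $\P_n$ of $\Omega$ into nonempty sets of diameter less than $1/n$, finer than the previous ones. We require that the sets $C_{n,i}$ and $\pi^{-1}W_{n-1}$ are unions of atoms, and that the maps $\lambda_l(\cdot,j)$ with $l<n$ are constant on atoms. Let $R_n$ be a term of the sequence $(E_l)_l$, later than those already chosen, such that
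\begin{equation}\label{mixing}
\sum_{P\in\P_n}\int\big|\EE(1_P|R_n)-\nu(P)\big|\,d\nu\leq\eps_n.
\end{equation}
Let $S_n\subseteq G$ be a finite set with $[\omega]_{R_n}\subseteq S_n\omega$ for all $\omega$.

\medskip
{\it (c) Copies of the labelled towers.} For each $\alpha=(P,j)\in\P_n\times I_n$ choose $\omega_\alpha\in P$. The sets $\pi(P)$ are uncountable, so we can arrange that the points $\pi\omega_\alpha$ lie in distinct orbits. Choose clopen neighborhoods $D_\alpha$ of these points, so small that:
\begin{itemize}
\item the sets $gD_\alpha$, for $g\in G_nS_n$ and all $\alpha$, are pairwise disjoint and have diameter less than $1/n$;
\item each of them is contained in $W_{n-1}$ or disjoint from it;
\item their union $U_n$ does not contain $O'_n$, and $\nu([\pi^{-1}U_n]_{R_n})\leq\eps_n$.
\end{itemize}
This is possible because $Z$ is free and $m$ has no atoms. Put $O_n=O'_n\setminus U_n$. On each of these sets $gD_\alpha$ which is disjoint from $W_{n-1}$, with $\alpha=(P,j)$, define
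$$\varphi=\begin{cases}1&\text{if }g\omega_\alpha\in Q_{n,j}\cap[\omega_\alpha]_{R_n},\\0&\text{otherwise.}\end{cases}$$
The value $1$ only occurs for $g\in S_n$. Therefore
\begin{equation}\label{collar}
z\in W_n\setminus W_{n-1}\text{ and }\varphi(z)=1\quad\Longrightarrow\quad G_nz\subseteq W_n.
\end{equation}

\medskip
{\it (d) Points with wrong averages.} The set
$$\Big\{\omega:\ \sum_{P\in\P_n}\big|(\mu_N*\delta_\omega)(P)-\nu(P)\big|\geq\frac1n\Big\}$$
is closed, and its measure tends to $0$ as $N\to\infty$. So for some $N=N_n\geq n$ it is contained in an $R_n$-saturated clopen set $H_n$ with $\nu(H_n)\leq\eps_n$.

\medskip
{\it (e) The labels.} For $j\in I_{n+1}$, let $\xi_{n,j}$ be given by Lemma \ref{towers} (3) for the relation $R_n$, the vector $M_n(\cdot,j)$ and the error $\eps_n$. Put
$$\lambda_n(\omega,j)=\begin{cases}
0&\text{if }\omega\in[\pi^{-1}U_n]_{R_n},\\
0&\text{if }\omega\in H_n\text{ and }j\notin J_{n+1},\\
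\xi_{n,j}(\omega)&\text{otherwise.}
\end{cases}$$
This map has the announced properties. Furthermore $\lambda_n(\omega,J_{n+1})\subseteq J_n$, and
\begin{equation}\label{law}
\|\lambda_n(\cdot,j)_*\nu-M_n(\cdot,j)\|\leq5\eps_n.
\end{equation}
This ends step $n$.

\medskip
The function $\varphi$ is now defined and locally constant on the open set $W=\bigcup_nW_n$. This set is dense, because it meets $\pi(P)$ for every $P\in\P_n$ and every $n$. So $Z_1=\{z:Gz\subseteq W\}$ is an invariant residual set. For $z\in Z_1$ define $x_z\in\{0,1\}^G$ by $x_z(g)=\varphi(gz)$, and let
$$X=\overline{\{(z,x_z):z\in Z_1\}}\subseteq Z\times\{0,1\}^G.$$
Every $(z,x)\in X$ satisfies $x(g)=\varphi(gz)$ whenever $gz\in W$. Thus the fibers over $Z_1$ are singletons. A nonempty closed invariant subset of $X$ projects onto $Z$, so it contains these fibers and equals $X$. This shows that $X$ is a minimal almost 1-1 extension of $Z$.

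\subsection{The system of labels}
Let $L=\prod_nI_n$. We write an element of $L^G$ as $\tau=(\tau_n(g))_{n\geq1,g\in G}$. Let $Y_N$ be the set of all $(\omega,\tau)\in\Omega\times L^G$ such that, for all $g,h\in G$,
\begin{align*}
\tau_n(g)&=\lambda_n(g\omega,\tau_{n+1}(g))&&\text{if }n<N,\\
\tau_n(g)&=\tau_n(h)&&\text{if }n\leq N\text{ and }(g\omega,h\omega)\in R_n.
\end{align*}
The sets $Y_N$ are closed and invariant, and they decrease to a system $Y$. We denote by $\N$ the compact convex set of stationary measures on $Y$ which project to $\nu$. For a measure $\rho$ on $\Omega\times L^G$, let $q_n(\rho)\in\triangle(I_n)$ be the law of $\tau_n(e)$.

We say that $\tau$ is {\it marked} if $\tau_n(g)\in J_n$ for all $n$ and $g$. Under either hypothesis of Proposition \ref{construction}, $\lambda_n((b,z),j)$ does not depend on $b$ when $j\in J_{n+1}$. Likewise, for marked $\tau$ the condition $(b,z,\tau)\in Y$ does not depend on $b$. Indeed, either the $R_n$ and $\xi_{n,j}$ are lifted from $Z$, or $j=0$ and $\tau=0$.

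\begin{lemma}\label{estimates}
Let $\rho$ be a stationary measure on $Y_N$ which projects to $\nu$. For every $n\leq N$,
\begin{gather}
\sum_{P\in\P_n}\sum_{i\in I_n}\big|\rho\{\omega\in P,\ \tau_n(e)=i\}-\nu(P)\,q_n(\rho)(i)\big|\leq\eps_n,\label{indep}\\
\|q_n(\rho)-M_n\cdots M_{N-1}\,q_N(\rho)\|\leq12\cdot2^{-n}.\label{telescope}
\end{gather}
\end{lemma}

\begin{proof}
Let $p_i(\omega)=\rho^\omega\{\tau_n(e)=i\}$. By Lemma \ref{disint} we have $p_i(g\omega)=\rho^\omega\{\tau_n(g)=i\}$, so $p_i$ is $R_n$-invariant almost everywhere. The term of index $(P,i)$ in (\ref{indep}) is therefore
$$\Big|\int\big(\EE(1_P|R_n)-\nu(P)\big)\,p_i\,d\nu\Big|.$$
Since $\sum_ip_i=1$, inequality (\ref{indep}) follows from (\ref{mixing}).

For $n<N$ we have $\tau_n(e)=\lambda_n(\omega,\tau_{n+1}(e))$, and $\lambda_n(\cdot,j)$ is constant on the atoms of $\P_{n+1}$. So (\ref{indep}) at level $n+1$ and (\ref{law}) give
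$$\|q_n(\rho)-M_nq_{n+1}(\rho)\|\leq\eps_{n+1}+5\eps_n\leq6\cdot2^{-n}.$$
The matrices do not increase the norm, and (\ref{telescope}) follows by summation.
\end{proof}

\begin{lemma}\label{simplex}
For every $\rho\in\N$ there is a unique $\kappa(\rho)=(k_n)_n\in K$ such that $\|q_n(\rho)-k_n\|\to0$. The map $\kappa:\N\to K$ is an affine homeomorphism. If $\kappa(\rho)\in F$, then $\rho=\beta\times\rho'$, where $\rho'$ is an invariant measure on $Z\times L^G$ under which $\tau$ is almost surely marked.
\end{lemma}

\begin{proof}
By (\ref{telescope}), the limit $k_n=\lim_NM_n\cdots M_{N-1}q_N(\rho)$ exists uniformly on $\N$, and $\|q_n(\rho)-k_n\|\leq12\cdot2^{-n}$. Uniqueness holds because $\|k_n-k'_n\|$ is nondecreasing in $n$ for $k,k'\in K$. Thus $\kappa$ is well defined, affine and continuous.

Suppose that $\kappa(\rho_1)=\kappa(\rho_2)$. Consider the partition of $Y$ into the sets $\{\omega\in P,\ \tau_n(e)=i\}$, with $P\in\P_n$ and $i\in I_n$. By (\ref{indep}), the distance between the restrictions of $\rho_1$ and $\rho_2$ to this partition tends to $0$. These partitions become finer as $n$ grows, so all these distances are $0$. Hence $(\omega,\tau(e))$ has the same law under both measures. If $\omega\in\Omega_0$, then $(\omega,\tau(e))$ determines every $\tau(g)$, because $\tau_n(g)=\tau_n(e)$ for large $n$. We conclude that $\rho_1=\rho_2$.

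Now let $k\in K$. For $j\in I_N$, consider the equivariant map $\omega\mapsto(\omega,\tau)\in Y_N$ given by $\tau_n(g)=\lambda_{n,N}(g\omega,j)$ for $n\leq N$ and $\tau_n(g)=0$ for $n>N$. Let $\sigma_{N,j}$ be the image of $\nu$, and let $\sigma_N=\sum_jk_N(j)\sigma_{N,j}$. This measure is stationary and $q_N(\sigma_N)=k_N$. By (\ref{telescope}), $\|q_n(\sigma_N)-k_n\|\leq12\cdot2^{-n}$ for $n\leq N$. So any accumulation point $\rho$ of $(\sigma_N)_N$ belongs to $\N$ and satisfies $\kappa(\rho)=k$.

If $k\in F$, only labels $j\in J_N$ occur in $\sigma_N$. For these labels $\tau$ is marked and depends only on $\pi\omega$. Since $m$ is invariant, each $\sigma_N$ has the product form of the statement, and so does $\rho$.
\end{proof}

\subsection{The fibers of the extension}
Let
$$Q=\{(\omega,t)\in\Omega\times L:\ \omega\in C_{n,i}\text{ and }t_n=i\text{ for some }n\geq1,\ i\in I_n\setminus\{0\}\}.$$
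As in (\ref{avoid}), if $(\omega,\tau)\in Y$ and $(\omega,\tau(e))\in Q$, then $\pi\omega\notin W$. We define an equivariant Borel map $\Psi:Y\to Z\times\{0,1\}^G$ by $\Psi(\omega,\tau)=(z,x)$, where $z=\pi\omega$ and
$$x(g)=\begin{cases}\varphi(gz)&\text{if }gz\in W,\\ 1_Q(g\omega,\tau(g))&\text{if }gz\notin W.\end{cases}$$
If $\tau$ is marked, $\Psi(b,z,\tau)$ does not depend on $b$.

We have $V_{l,i}\subseteq O_n$ for $l>n$, so $1_Q$ is continuous on the clopen set $\{\pi\omega\notin O_n\}$. Let $Z_0$ be the set of points whose orbit misses $\bigcap_nO_n$. It is invariant and $m(Z_0)=1$. If $\pi\omega\in Z_0$, then $1_Q$ is continuous at every point $(g\omega,t)$.

The coordinate $x(e)$ agrees with a continuous function on $Y$ as long as $z\notin O_n\cup(W\setminus W_n)$, and the $m$-measure of this set tends to $0$. By equivariance the same holds for the other coordinates, with translated sets. Consequently,
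\begin{equation}\label{continuity}
\Psi_*\text{ is continuous on the set of measures on $Y$ which project to }m.
\end{equation}

\begin{lemma}\label{fibers}
Let $z\in Z_0$.
\begin{enumerate}
\item If $(z,x)\in X$, then $(z,x)\in\Psi(Y)$.
\item If $(\omega,\tau)\in Y$, $\omega\in\Omega_0$ and $\pi\omega=z$, then $\Psi(\omega,\tau)\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha=(P,j)\in\P_n\times I_n$, and let $h\in G$ satisfy $h\omega_\alpha\in[\omega_\alpha]_{R_n}$. We define a point $y(n,\alpha,h)=(\omega',\tau')$ of $Y_n$ by $\omega'=h\omega_\alpha$ and
$$\tau'_l(g)=\begin{cases}\lambda_{l,n}(g\omega',j)&\text{if }l\leq n\text{ and }g\omega'\in[\omega']_{R_n},\\0&\text{otherwise.}\end{cases}$$
Then $(g\omega',\tau'(g))\in Q$ if and only if $g\omega'\in Q_{n,j}\cap[\omega_\alpha]_{R_n}$. So, by (c) and (\ref{avoid}), for all $z'\in hD_\alpha$ and $g\in G_n$,
\begin{equation}\label{copy}
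1_Q(g\omega',\tau'(g))=\begin{cases}\varphi(gz')&\text{if }gz'\notin W_{n-1},\\0&\text{if }gz'\in W_{n-1}.\end{cases}
\end{equation}

\medskip
{\it Claim:} Suppose that $n_r\to\infty$, that $y(n_r,\alpha_r,h_r)\to(\omega,\tau)$ with $\pi\omega=z$, and that $z_r\in(h_rD_{\alpha_r}\cap Z_1)\setminus W_{n_r-1}$. Then $(\omega,\tau)\in Y$ and $(z_r,x_{z_r})\to\Psi(\omega,\tau)$.

\medskip
Clearly $(\omega,\tau)\in Y$ and $z_r\to z$. Fix $g\in G$. If $gz\in W$, then $\varphi(gz_r)=\varphi(gz)$ for large $r$. Suppose that $gz\notin W$. By (\ref{copy}) and the continuity of $1_Q$ at $(g\omega,\tau(g))$, we only have to exclude that $gz_r\in W_{n_r-1}$ and $\varphi(gz_r)=1$ for infinitely many $r$. For such $r$, let $l_r<n_r$ be the step at which $\varphi(gz_r)$ was defined. Each $W_l$ is closed and misses $gz$, so $l_r\to\infty$. Then $g^{-1}\in G_{l_r}$ for large $r$, and (\ref{collar}) gives $z_r\in W_{l_r}\subseteq W_{n_r-1}$. This contradiction proves the claim.

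\medskip
{\bf 1.} If $x(g)=0$ whenever $gz\notin W$, then $(z,x)=\Psi(\omega,0)$ for any $\omega\in\pi^{-1}(z)$. Otherwise we may assume, after a translation, that $z\notin W$ and $x(e)=1$. Take $z_r\in Z_1$ with $(z_r,x_{z_r})\to(z,x)$ and $\varphi(z_r)=1$. The step $n_r$ at which $\varphi(z_r)$ was defined tends to infinity. By (c), $z_r\in h_rD_{\alpha_r}\setminus W_{n_r-1}$ for some $\alpha_r$ and $h_r$ for which $y(n_r,\alpha_r,h_r)$ is defined. We apply the claim to a convergent subsequence of these points.

\medskip
{\bf 2.} If $z\in Z_1$, then $\Psi(\omega,\tau)=(z,x_z)$. Otherwise we may assume that $z\notin W$. Let $P_r$ be the atom of $\P_r$ containing $\omega$, and put $\alpha_r=(P_r,\tau_r(e))$. By (b), $P_r$ misses $\pi^{-1}W_{r-1}$, so $D_{\alpha_r}$ misses $W_{r-1}$. Also $D_{\alpha_r}$ meets the dense set $Z_1$. By the claim, it suffices to show that $(\omega_r,\tau^r)=y(r,\alpha_r,e)$ converges to $(\omega,\tau)$.

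It is clear that $\omega_r\to\omega$. Given $g$ and $l$, choose $n\geq l$ with $(\omega,g\omega)\in R_n$. For large $r$ we have $(\omega_r,g\omega_r)\in R_n$, and then
$$\tau^r_n(g)=\lambda_{n,r}(\omega_r,\tau_r(e))=\lambda_{n,r}(\omega,\tau_r(e))=\tau_n(e)=\tau_n(g).$$
Hence $\tau^r_l(g)=\lambda_{l,n}(g\omega_r,\tau_n(g))$, which equals $\tau_l(g)$ for large $r$.
\end{proof}

\subsection{The stationary measures of the extension}

\begin{proof}[Proof of Proposition \ref{construction}]
By Lemma \ref{fibers} (2) and (\ref{continuity}), $\Psi_*$ is a continuous affine map from $\N$ to $\M_\mu(X)$. We show that $\Psi_*\circ\kappa^{-1}$ has the required properties.

\medskip
{\bf 1.} {\it Surjectivity.} By the Krein-Milman theorem it is enough to reach every ergodic $\theta\in\M_\mu(X)$. Such a measure projects to $m$. By Lemma \ref{fibers} (1) and measurable selection, there is a measure $\rho$ on $Y$ with $\Psi_*\rho=\theta$. The set of all such $\rho$ is convex and stable under convolution by $\mu$, and it is compact by (\ref{continuity}). So it contains stationary measures. They form a closed face of $\M_\mu(Y)$, because $\theta$ is ergodic. We may therefore take $\rho$ stationary and ergodic. There are two cases.

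Suppose first that $\rho\{\tau_n(e)\notin J_n\}>0$ for some $n$. By (e), $\tau_n(e)\notin J_n$ implies $\tau_{n+1}(e)\notin J_{n+1}$ and $\omega\notin H_n$. By induction it implies $\omega\notin H_l$ for all $l\geq n$, and hence $\mu_{N_l}*\delta_\omega\to\nu$. On the other hand, the projection $\nu'$ of $\rho$ to $\Omega$ is stationary and ergodic, so $\mu_N*\delta_\omega\to\nu'$ almost surely. Thus $\nu'=\nu$ and $\rho\in\N$.

In the remaining case $\tau$ is almost surely marked, by (\ref{harnack}). Let $\rho'$ be the projection of $\rho$ to $Z\times L^G$, and put $\tilde\rho=\int\delta_b\times\rho'_b\,d\beta(b)$. This measure is stationary. It projects to $\rho'$, and it also projects to $\nu$, since $\rho'_b$ projects to $m_b=m$. For marked $\tau$, neither membership in $Y$ nor the value of $\Psi$ depends on $b$. Hence $\tilde\rho\in\N$ and $\Psi_*\tilde\rho=\theta$.

\medskip
{\bf 2.} {\it Injectivity.} For $i\in I_n\setminus\{0\}$ let $X_{n,i}=\{(z,x):z\in V_{n,i}\setminus W,\ x(e)=1\}$. The sets $V_{n,i}$ are pairwise disjoint over all $n$ and $i$, so
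\begin{equation}\label{read}
\Psi^{-1}(X_{n,i})=\{(\omega,\tau)\in Y:\ \omega\in C_{n,i},\ \tau_n(e)=i\}.
\end{equation}
Let $\rho\in\N$ and $\theta=\Psi_*\rho$. By (\ref{indep}) and the choice of $\eps_n$,
\begin{equation}\label{decode}
\sum_{i\neq0}\Big|\frac{\theta(X_{n,i})}{\nu(C_{n,i})}-q_n(\rho)(i)\Big|\leq2^{-n}.
\end{equation}
Thus $\theta$ determines the probability vector $q_n(\rho)$ up to an error which tends to $0$. By Lemma \ref{simplex} it determines $\kappa(\rho)$ and $\rho$.

\medskip
{\bf 3.} {\it Invariant measures.} Let $\rho\in\N$, $\theta=\Psi_*\rho$ and $k=\kappa(\rho)$. If $k\in F$, write $\rho=\beta\times\rho'$ as in Lemma \ref{simplex}. Then $\theta$ is the image of the invariant measure $\rho'$ under $(z,\tau)\mapsto\Psi(b,z,\tau)$. This map does not depend on $b$, so it is equivariant and $\theta$ is invariant.

Conversely, suppose that $\theta$ is invariant and that the boundary is not trivial. For almost every $b$ we have $\theta=\theta_b=\Psi_*\rho_b$, and $\rho_b$ projects to $\delta_b$. Taking $b\notin B_*$, we get from (\ref{read}) that $\theta(X_{n,i})=0$ for all $n$ and all $i\notin J_n$. By (\ref{decode}), the mass which $k_n$ gives to $I_n\setminus J_n$ tends to $0$. This mass is nondecreasing in $n$, by the definition of a marked sequence. So it vanishes, and $k\in F$.
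\end{proof}

\section{Free subshifts with a unique stationary measure}

In this section we prove that bases always exist.

\begin{proposition}\label{base}
There is a subshift $Z\subseteq\{0,1\}^G$ which is a base.
\end{proposition}

Let $\Sigma$ be a compact zero-dimensional metric space with a probability measure, and let $\PP$ be the product measure on $\Sigma^G$. Consider a countable family $\A=(A_i)_{i\in I}$ of clopen subsets of $\Sigma^G$. Each $A_i$ comes with a nonempty finite {\it domain} $D_i\subseteq G$ and depends only on the coordinates in $D_i$. The family defines the closed invariant set
$$X(\A)=\{x\in\Sigma^G:\ gx\notin A_i\text{ for all }g\in G,\ i\in I\}.$$
For $\eta>0$, the {\it $\eta$-cost} of $A_i$ is $|D_i|\,\PP(A_i)\exp(3\eta|D_i|)$. We call $\A$ {\it sparse} if, for some $\eta>0$, the sum of the $\eta$-costs is at most $\eta/2$. In the next two subsections we fix such $\A$ and $\eta$.

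\subsection{Resampling}
A {\it constraint} is a pair $a=(i,g)\in I\times G$. We put $D(a)=D_ig$ and $p(a)=\PP(A_i)$, and we say that $x$ {\it violates} $a$ if $gx\in A_i$. Two constraints {\it overlap} if their domains meet. Sparseness means that, for every $h\in G$,
\begin{equation}\label{sparse}
\sum_{a:\ h\in D(a)}p(a)\exp(3\eta|D(a)|)\leq\eta/2.
\end{equation}

We use an equivariant version of the algorithm of \cite{MT}. Give $\Sigma'=\Sigma^{\NN}\times\{0,1\}^{\NN}$ the product measure, uniform on the factors $\{0,1\}$, and let $\PP'$ be the product measure on $(\Sigma')^G$. A point $y\in(\Sigma')^G$ provides each $h\in G$ with a stack of symbols $y(h,0),y(h,1),\ldots$ and with a sequence of coins. Fix a sequence $(i(t))_{t\geq1}$ which takes every value in $I$ infinitely often. The constraint $(i,g)$ is {\it examined at time $t$} if $i=i(t)$, the $t$-th coin of $g$ is $1$, and the $t$-th coin of every other element of $D_i^{-1}D_ig$ is $0$. Constraints examined at the same time do not overlap. Almost surely, every constraint is examined infinitely often.

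Put $\Phi_0(y)(h)=y(h,0)$. At time $t\geq1$, every constraint which is examined and is violated by $\Phi_{t-1}(y)$ is {\it resampled}: each element of its domain takes the next symbol of its stack. The result is $\Phi_t(y)$. The maps $\Phi_t:(\Sigma')^G\to\Sigma^G$ are continuous and equivariant.

A {\it history} is a nonempty word $w=a_1\cdots a_n$ of constraints whose overlap graph on $\{1,\ldots,n\}$ is connected, considered up to exchanges of consecutive letters which do not overlap (compare \cite{KS}). Put $D(w)=\bigcup_rD(a_r)$ and $p(w)=\prod_rp(a_r)$. Let $A_w$ be the set of all $y$ such that, for every $r$, the configuration
$$h\mapsto y\big(h,|\{s<r:h\in D(a_s)\}|\big)$$
violates $a_r$. It is clopen with domain $D(w)$. The $n$ conditions involve disjoint sets of symbols, so $\PP'(A_w)=p(w)$. Let $\HH$ be the set of histories $w$ with $e\in D(w)$. The next estimate is a tree bound of the kind used in cluster expansions (compare \cite{KP}).

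\begin{lemma}\label{count}
We have $\sum_{w\in\HH}p(w)\exp(2\eta|D(w)|)\leq\eta$.
\end{lemma}

\begin{proof}
Number the letters of a history of length $n$ in any of the $n!$ possible ways. We get an $n$-tuple of constraints and an acyclic orientation of its overlap graph, and these determine the history and the numbering. By Stanley's theorem \cite{St} and Whitney's broken circuit theorem, a graph has at most as many acyclic orientations as it has acyclic sets of edges. In a connected graph on $n$ vertices, each such set is one of the $2^{n-1}$ subsets of some spanning tree.

Put $u(a)=2p(a)\exp(2\eta|D(a)|)$. It follows that the sum in the statement is at most $\sum_{a:\,e\in D(a)}T(a)$, where
$$T(a)=\sum_{n\geq1}\frac1{(n-1)!}\sum_{\mathfrak t}\ \sum_{(a_1,\ldots,a_n)}\ \prod_{r=1}^nu(a_r).$$
Here $\mathfrak t$ runs over the trees on $\{1,\ldots,n\}$, and the last sum runs over the tuples with $a_1=a$ in which neighbors in $\mathfrak t$ overlap. Let $T_d(a)$ be the contribution of the trees of height at most $d$ from the root $1$. Then $T_0=u$, and removing the root gives
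$$T_{d+1}(a)=u(a)\exp\Big(\sum_{a'\text{ overlapping }a}T_d(a')\Big).$$
By (\ref{sparse}) and induction, $T_d(a)\leq u(a)\exp(\eta|D(a)|)$ for every $d$. We let $d\to\infty$ and apply (\ref{sparse}) once more.
\end{proof}

Given $y$, consider the pairs $(a,t)$ such that $a$ is resampled at time $t$, and join two of them if their constraints overlap. The connected components are called {\it clusters}. The domain of a cluster is the union of the domains of its constraints, so distinct clusters have disjoint domains. Let $c(y)$ be the cluster whose domain contains $e$, or the empty set if there is none.

If $c(y)$ is finite and nonempty, we identify it with the history $w\in\HH$ obtained by listing it chronologically. Then $y\in A_w$. If $c(y)$ is infinite, then $y\in A_w$ for infinitely many $w\in\HH$. To see this, take an arbitrarily large finite connected subset of $c(y)$ whose domain contains $e$, and add recursively all the earlier neighbors of its elements. Each pair has finitely many earlier neighbors, so the result is finite. Its chronological list $w$ satisfies $y\in A_w$.

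By Lemma \ref{count} and the Borel-Cantelli lemma, almost surely all the clusters are finite. Then $\lim_t\Phi_t(y)$ exists. It lies in $X(\A)$ almost surely, since every constraint is examined infinitely often. Taking the image of $\PP'$, we obtain:
\begin{equation}\label{invariant}
X(\A)\text{ is nonempty and carries an invariant measure.}
\end{equation}

Let $\F\subseteq\HH$ be a nonempty finite set, and let $r$ be the largest length of its elements. We call $y$ {\it $(\F,T)$-late} unless $\{1,\ldots,T\}$ contains $r+1$ disjoint intervals during each of which all the letters of all the elements of $\F$ are examined. This is a clopen event whose domain does not depend on $T$, and its probability tends to $0$ as $T\to\infty$.

\begin{lemma}\label{late}
If $c(y)\in\F\cup\{\emptyset\}$ and $y$ is not $(\F,T)$-late, then no constraint whose domain contains $e$ is resampled after time $T$.
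\end{lemma}

\begin{proof}
No element of $c(y)$ occurs during one of the $r+1$ intervals. Throughout this interval the symbols on the domain of $c(y)$ do not change, and each constraint of $c(y)$ is examined without being resampled. So none of these constraints is violated at the end of the interval. The first later element of $c(y)$ would see the same symbols, hence it does not exist.
\end{proof}

\subsection{Reducing the set of stationary measures}

\begin{lemma}\label{reduce}
For every clopen set $A\subseteq\Sigma^G$ and every $\delta>0$, there are a sparse family $\A'$ in $(\Sigma')^G$ and a continuous equivariant map $\Phi:X(\A')\to X(\A)$ such that the numbers $\rho(\Phi^{-1}A)$, for $\rho\in\M_\mu(X(\A'))$, lie in an interval of length $\delta$.
\end{lemma}

\begin{proof}
Let $\eps>0$. Choose a nonempty finite set $\F_0\subseteq\HH$ such that
$$\sum_{w\in\HH\setminus\F_0}p(w)\exp(2\eta|D(w)|)\leq\eps\eta/2.$$
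Choose $T_0$ such that the set $A''$ of $(\F_0,T_0)$-late points has probability at most $\eps$. Put $A'=\Phi_{T_0}^{-1}A$, and let $D$ be a common domain of $A'$ and $A''$. Put $\gamma=\eps^2/|D|^2$, and fix $\eta'>0$ with $3\eta'\leq\eta/2$ and $3\eta'|D|\leq\gamma$.

The family $\A'$ consists of five kinds of events. The first two involve an integer $n_0$ and sets $S_n\subseteq G$ with $|S_n|=n$, which will be chosen afterwards.

\medskip
(i) For each $n\geq n_0$, the event, with domain $DS_n$, that
$$\Big|\frac1n\sum_{g\in S_n}1_{A'}(gy)-\PP'(A')\Big|>\eps\quad\text{or}\quad\frac1n\sum_{g\in S_n}1_{A''}(gy)>2\eps.$$
The set $S_n$ splits into at most $|D|^2$ classes in each of which the sets $Dg$ are disjoint. We use the following form of Hoeffding's inequality \cite[Theorem 2.1]{Ja}: if $n$ variables with values in $[0,1]$ split into $\chi$ classes of independent variables, then their average exceeds its mean by $\eps$ with probability at most $\exp(-2\eps^2n/\chi)$. So this event has probability at most $3\exp(-2\gamma n)$, and $\eta'$-cost at most $3|D|n\exp(-\gamma n)$.

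\medskip
(ii) For each $n\geq n_0$, all the events $\{y: gy\in A_{w_g}\text{ for every }g\in S\}$, where $S\subseteq S_n$, $w_g\in\HH\setminus\F_0$, and the sets $D(w_g)g$ are disjoint with total cardinality $d\geq\eps n$. The domain is the union of these sets. Since $d\leq\frac2\eta\exp(\eta d/2)$, the $\eta'$-cost of such an event is at most
$$\frac2\eta\exp(\eta d)\prod_{g\in S}p(w_g)\leq\frac2\eta\exp(-\eta\eps n)\prod_{g\in S}p(w_g)\exp(2\eta|D(w_g)|).$$
For a given $n$, these costs add up to at most
$$\frac2\eta\exp(-\eta\eps n)\Big(1+\frac{\eps\eta}2\Big)^n\leq\frac2\eta\exp(-\eta\eps n/2).$$

\medskip
These bounds do not depend on the sets $S_n$. We fix $n_0$ such that the total cost of (i) and (ii) is at most $\eta'/4$. Next we fix $N$ with $\max_g\mu_N(g)\leq\eps/n_0$. Let $g_1,g_2,\ldots$ be distinct elements of $G$ which include the support of $\mu_N$ and for which $\mu_N(g_n)$ is nonincreasing. Put $S_n=\{g_1,\ldots,g_n\}$. Then
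\begin{equation}\label{layers}
\mu_N=\sum_{n\geq1}s_n\,\frac{1_{S_n}}n,\qquad\text{where }s_n=n\big(\mu_N(g_n)-\mu_N(g_{n+1})\big)\geq0.
\end{equation}
We have $\sum_ns_n=1$ and $\sum_{n<n_0}s_n\leq\eps$. The remaining events are the following.

\medskip
(iii) The events $A_w$ for $w\in\HH\setminus\F_1$, where $\F_1$ is a large finite set.

(iv) The event that $y$ is $(\F_1,T_1)$-late, where $T_1$ is large.

(v) For each $i\in I$, the event, with domain $D_i^{-1}D_i$, that $(i,e)$ is not examined at any time in $(T_1,t_i]$, where $t_i$ is large.

\medskip
We choose $\F_1$ using Lemma \ref{count}, then $T_1$, and then the $t_i$, so that the total cost of (iii), (iv) and (v) is at most $\eta'/4$. Thus $\A'$ is sparse.

Let $y\in X(\A')$. By (iii), $c(gy)\in\F_1\cup\{\emptyset\}$ for every $g$. By (iv) and Lemma \ref{late}, nothing is resampled after time $T_1$. By (v), every constraint is examined after that time, so $\Phi_{T_1}(y)\in X(\A)$. We let $\Phi$ be the restriction of $\Phi_{T_1}$ to $X(\A')$.

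Let $n\geq n_0$. Fewer than $\eps n$ elements $g\in S_n$ satisfy $c(gy)\notin\F_0\cup\{\emptyset\}$. Otherwise, choosing one of them in each cluster domain which contains some, we would place $y$ in an event of kind (ii). Let
$$E=\{y\in X(\A'):\ \Phi(y)(e)\neq\Phi_{T_0}(y)(e)\}.$$
By (i) and Lemma \ref{late}, at most $3\eps n$ elements $g\in S_n$ satisfy $gy\in E$.

Now let $\rho\in\M_\mu(X(\A'))$. From $\rho=\mu_N*\rho$ and (\ref{layers}) we get $\rho(E)\leq4\eps$ and $|\rho(A')-\PP'(A')|\leq2\eps$. If $D_A$ is a domain of $A$, then $\Phi^{-1}A$ and $A'$ agree on $X(\A')$ outside $\bigcup_{h\in D_A}h^{-1}E$. By (\ref{harnack}),
$$|\rho(\Phi^{-1}A)-\PP'(A')|\leq\Big(2+4\sum_{h\in D_A}c_h\Big)\eps.$$
The factor in parentheses depends only on $A$ and $\mu$, so it suffices to take $\eps$ small.
\end{proof}

\subsection{Construction of the base}

\begin{proof}[Proof of Proposition \ref{base}]
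We start from the free subshift of \cite{ABT}. Enumerate $G\setminus\{e\}=\{h_1,h_2,\ldots\}$. Choose sets $F_i\subseteq G$ of cardinality $n_i$ with $F_i\cap F_ih_i=\emptyset$, and let
$$A_i=\{x\in\{0,1\}^G:\ x(g)=x(gh_i)\text{ for every }g\in F_i\}.$$
For the uniform measure and $\eta=1/10$, the cost of $A_i$ is $2n_i2^{-n_i}\exp(3n_i/5)$. Since $\log2>3/5$, the family $\A_0=(A_i)_i$ is sparse if the $n_i$ are large enough. A point fixed by $h_i$ belongs to $A_i$, so $X(\A_0)$ is free.

Let $(C_k)_{k\geq1}$ list every clopen subset of $\{0,1\}^G$ infinitely often. We construct sparse families $\A_k$ and continuous equivariant maps $\Theta_k:X(\A_k)\to X(\A_0)$, with $\Theta_0$ the identity. The set $\Theta_{k-1}^{-1}C_k$ is the trace on $X(\A_{k-1})$ of a clopen set $A$. We apply Lemma \ref{reduce} to $\A_{k-1}$, $A$ and $\delta=1/k$, and we put $\A_k=\A'$ and $\Theta_k=\Theta_{k-1}\circ\Phi$.

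The subshifts $\Theta_k(X(\A_k))$ decrease. Each carries an invariant measure by (\ref{invariant}), so their intersection carries an invariant measure $m$. Stationary measures lift through $\Theta_k$, so any two stationary measures on the intersection differ by at most $1/k$ on $C_k$, for every $k$. Hence $m$ is the only one. Let $Z$ be a minimal subset of the intersection. It carries a stationary measure, which must be $m$. It is free, hence infinite, and so it is a Cantor set.
\end{proof}

\section{Characterization of Choquet simplices with a closed face}

Let ${\rm Aff}(K)$ be the space of continuous affine real functions on $K$, with the pointwise order. We use two classical theorems, for which we refer to \cite{Go}.

{\it Edwards' separation theorem.} If $f\leq f'$ are bounded functions on a Choquet simplex $K$, with $f$ convex and upper semicontinuous and $f'$ concave and lower semicontinuous, then some element of ${\rm Aff}(K)$ lies between them.

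{\it The Effros-Handelman-Shen theorem} \cite{EHS}. A countable unperforated ordered abelian group with order unit and with the Riesz interpolation property is the direct limit of a sequence of groups $\ZZ^{I_n}$, with the usual order and with order units $u_n$, under positive unit-preserving homomorphisms.

\begin{lemma}\label{marked}
Let $F$ be a nonempty closed face of a metrizable Choquet simplex $K$. Then $(K,F)$ is affinely homeomorphic to the pair associated to a marked sequence. If $F$ is a single point, we can take $J_n=\{0\}$ for every $n$.
\end{lemma}

\begin{proof}
Fix an extreme point $v$ of $F$, and let $H=\{f\in{\rm Aff}(K):f(v)\in\ZZ\}$. This group has the interpolation property. Indeed, let $f_1,f_2\leq f_3,f_4$ in $H$. The function equal to $\min(f_3,f_4)$ outside $v$ and to $\max(f_1,f_2)$ at $v$ is concave and lower semicontinuous. An element of ${\rm Aff}(K)$ between $\max(f_1,f_2)$ and this function belongs to $H$.

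For $k\notin F$, take $f\in{\rm Aff}(K)$ with $f\leq1$, $f|_F\leq0$ and $f(k)>0$. An element of ${\rm Aff}(K)$ between $\max(f,0)$ and $1_{K\setminus F}$ vanishes on $F$ and is positive at $k$. Since $K$ is metrizable, $F$ is the common zero set of countably many nonnegative functions $\psi_r\in H$.

Take a countable subgroup $H_0\subseteq H$ with the interpolation property which contains $1$, the functions $\psi_r$, and a dense subset of $\{f:f(v)=0\}$. It is obtained by adding interpolating elements countably many times. Its rational span is dense in ${\rm Aff}(K)$. Every state $s$ of $(H_0,1)$ satisfies $\min f\leq s(f)\leq\max f$. So it extends to a positive normalized functional on ${\rm Aff}(K)$, which is the evaluation at a unique point of $K$. Thus $K$ is the state space of $(H_0,1)$.

Write $(H_0,1)$ as the direct limit of groups $(\ZZ^{I_n},u_n)$. Let $f_{n,i}\in H_0$ be $u_n(i)$ times the image of the $i$-th basis vector. Then $f_{n,i}\geq0$ and $\sum_if_{n,i}=1$. If $a_n$ is the matrix of the map $\ZZ^{I_n}\to\ZZ^{I_{n+1}}$, put $M_n(i,j)=u_n(i)a_n(j,i)/u_{n+1}(j)$. The columns of $M_n$ are probability vectors, and
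\begin{equation}\label{unity}
f_{n,i}=\sum_jM_n(i,j)f_{n+1,j}.
\end{equation}
The state space of a direct limit is the inverse limit of the state spaces. So $k\mapsto(f_{n,i}(k))_{n,i}$ is an affine homeomorphism from $K$ onto $\varprojlim_n(\triangle(I_n),M_n)$.

The numbers $f_{n,i}(v)$ are integers, so exactly one of them equals $1$. We call its index $0$. Evaluating (\ref{unity}) at $v$ gives $M_n(0,0)=1$. Let $J_n$ be the set of indices $i$ such that $f_{n,i}$ is not identically zero on $F$. It contains $0$, and it equals $\{0\}$ if $F=\{v\}$. By (\ref{unity}), $j\in J_{n+1}$ and $M_n(i,j)>0$ imply $i\in J_n$. We have thus defined a marked sequence.

If $k\in F$, then $f_{n,i}(k)=0$ for all $n$ and all $i\notin J_n$. Conversely, suppose that $k$ has this property. Each $\psi_r$ is a nonnegative combination of the $f_{n,i}$ for some $n$. Only indices outside $J_n$ occur, because $\psi_r$ vanishes on $F$. So $\psi_r(k)=0$ for every $r$, and $k\in F$.
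\end{proof}

\section{Proof of the main theorems}

Let $K$ be a metrizable Choquet simplex and $F$ a nonempty closed face, which we take to be a single extreme point if $G$ is not amenable. Let $Z$ be a subshift which is a base. Lemma \ref{marked} and Proposition \ref{construction} give a minimal almost 1-1 extension $X(Z)\subseteq Z\times\{0,1\}^G$ of $Z$ such that $\M_\mu(X(Z))$ is affinely homeomorphic to $K$. It is a subshift on the product alphabet, and it is free because $Z$ is free.

\subsection{Proof of Theorem A}
By \cite[Theorem 1.1]{CCG} there is a regular Toeplitz subshift $Z$ over $O$. This means that there is a factor map $Z\to O$ under which Haar-almost every point has a single preimage.

The walk induced by $\mu$ on each finite group $G/\Gamma_n$ is irreducible, so the Haar measure is the only stationary measure on $O$. It has exactly one lift to $Z$. This lift is invariant, because its translates are lifts as well, and it is the only stationary measure on $Z$. So $Z$ is a base.

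The fibers of $X(Z)\to Z$ are singletons over a residual set, and the points of $Z$ which are alone in their fiber over $O$ form a residual set. Hence $X(Z)$ is an almost 1-1 extension of $O$. Being a minimal subshift, it is Toeplitz. \qed

\subsection{Proof of Theorem B}
Take $X(Z)$, where $Z$ is the subshift of Proposition \ref{base}. \qed

\subsection{Proof of Theorem C}
Carry out the two preceding proofs with the given face $F$. By the last assertion of Proposition \ref{construction}, the invariant measures of $X(Z)$ correspond to $F$. \qed

\end{document}
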